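# Comment on the density of states of a two-dimensional *d*-wave superconductor with Gaussian disorder

Claude

*Autonomous unpublished manuscript*

Ziegler, Hettler and Hirschfeld [1] solved a lattice model of a *d*-wave superconductor with Lorentzian disorder of width $\gamma$. They found a Fermi-level density of states (DOS) of order $\gamma\ln(1/\gamma)$. Nersesyan and Tsvelik [2] objected that this solution lacks the higher powers of $\ln E$ produced by perturbation theory [3]. They argued that Gaussian disorder must behave differently, and asked for a calculation with another distribution that recovers those logarithms. The response [4] was a positive lower bound for a class of distributions, the Gaussian included. It was later observed [5] that the model of Ref. [1] has an extra conservation law, which places it in the symmetry class of a normal metal. For the generic superconductor, of class CI, field theory predicts a DOS vanishing at $E=0$ [5,6], whereas the self-consistent Born approximation gives an exponentially small value [7].

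These predictions are not theorems. The rigorous upper bounds known to us are Wegner estimates [8], which deteriorate as the disorder weakens, and the rigorous treatment of nodal points in Ref. [9] concerns a hierarchical model in three dimensions. The closest mathematical work is that of Gabriel and Rosati [10] and Deng and Shen [11] on the four-dimensional Anderson model, where disorder is also marginal. Reference [11] controls the expansion on a torus as long as the variance times the logarithm of the ratio of scales is small. Here we prove the leading-logarithm law for the DOS in the corresponding regime on the infinite lattice. We also bound the DOS at all lower energies, where the expansion is no longer available.

Consider on $\mathbb Z^2$ the Hamiltonian
$$H=\big[-2(\cos rp_1+\cos rp_2)-\mu+V_x\big]\tau_3+2\Delta(\cos p_1-\cos p_2)\tau_1 ,\tag{1}$$
with $\Delta>0$, $|\mu|<4$ and independent centred Gaussian $V_x$ of variance $g$. The standard model has $r=1$, and that of Ref. [1] has $r=2$. There are $4r$ nodes $p_a$, with velocities $v_F,v_\Delta$. Put $G(z)=(H-z)^{-1}$ and
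$$\mathcal G(z)=\langle{\rm tr}\,G_{00}(z)\rangle=\int\frac{dn(E)}{E-z},\qquad \rho_\epsilon=\frac1\pi{\rm Im}\,\mathcal G(i\epsilon),\qquad \mathcal N(E)=n([-E,E]).$$
The Fermi-level DOS is the limit of $\rho_\epsilon$ as $\epsilon\to0$. Without disorder $\mathcal N(E)\simeq c_0E^2$, where $c_0=2r/\pi v_Fv_\Delta$. We prove the following for small $g$, with positive constants $c,C,\theta_0$ depending only on $r,\mu,\Delta$.

**(i)** In both models
$$\rho_\epsilon\le e^{-c/g}\quad(0<\epsilon\le e^{-C/g}),\qquad \mathcal N(E)\le CE^2+e^{-c/g}E\quad(E>0).\tag{2}$$

**(ii)** For $r=2$ also $\rho_\epsilon\ge e^{-C/g}$ when $0<\epsilon\le1$. Thus (2) is sharp up to the constant in the exponent.

**(iii)** Let $\mu\ne0$. If $g,E\to0$ with $g\ln(1/E)/2\pi v_Fv_\Delta\to\theta\in(0,\theta_0)$, then
$$\frac{\mathcal N(E)}{c_0E^2}\to Z(\theta)^2=\begin{cases}1+8\theta+51\theta^2+\dots,&r=1,\\ 1+16\theta+210\theta^2+\dots,&r=2.\end{cases}\tag{3}$$

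The full function $Z$ is defined as follows. Let $S=\bigoplus_a(e_\varphi\cdot\nabla H_0(p_a))^{-1}$, where $H_0(p)$ is the clean Hamiltonian and $e_\varphi=(\cos\varphi,\sin\varphi)$. Let a bar denote $v_Fv_\Delta\int d\varphi/2\pi$, so that $\overline{S^2}=1$. For a tensor $\Gamma=\sum_iA_i\otimes B_i$ of matrices in node and Nambu space, solve
$$\frac{d\Gamma}{d\theta}=\sum_{ij}\overline{A_jSA_iSB_j\otimes B_i+A_i\otimes A_jSB_iSB_j+A_iSA_j\otimes(B_jSB_i-B_iSB_j)},$$
$$\frac{d\ln Z}{d\theta}=\frac1{8r}\sum_i{\rm tr}\,A_iB_i .\tag{4}$$
Initially $Z=1$, and the block $(a,b;c,d)$ of $\Gamma$ is $\tau_3\otimes\tau_3$ if $p_a+p_c=p_b+p_d$ modulo $2\pi$ and zero otherwise. One-loop equations of this kind are familiar [3,5]. What is new in (iii) is the proof that they give the DOS of (1).

We begin by carrying perturbation theory to an order $N\sim1/g$. The tool is the Polchinski equation, written for cumulants as by Duch [12]. The balance between factorials and logarithms goes back to Ref. [13], and truncation at logarithmic order is used in Ref. [11].

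Write $V=\lambda v$ with $\lambda=\sqrt g$, and $H=H_0+U$. From now on $H_0$ has a chemical potential $\hat\mu$ near $\mu$, and
$$U=\Big(\lambda v+\sum_{k=1}^N\nu_k\lambda^{2k}\Big)\tau_3 .$$
The numbers $\nu_k$, $N$ and $\hat\mu$ will be fixed below, and constants are uniform in $N$ and $\hat\mu$. Put $G^0=(H_0-z)^{-1}$ and $\int_p=\int d^2p/(2\pi)^2$. The function $\omega(p)=\|H_0(p)\|$ is comparable to the distance from $p$ to the nodes.

Take a smooth $\chi$, equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$. With $\Lambda=\Lambda_t=\Lambda_0e^{-t}$ and $\Lambda_0>\max\omega$, define
$$K_t=\chi(\omega/\Lambda)\,G^0,\qquad 0\le t\le N,\quad |z|\le\Lambda/2 .$$
At any time $s\le N$, provided $|{\rm Im}\,z|\ge\Lambda_s/8$, we may instead finish the flow by setting $K_t=K_s+(t-s)(G^0-K_s)$ for $s\le t\le s+1$. In both stages $\dot K$ is supported in $\omega\le6\Lambda$, and $|\dot K|+\Lambda|\nabla\dot K|\le C/\Lambda$. For each fixed $p$, $\dot K(p)$ is nonzero during a total time less than 2.

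The formal series $W=U(1+K_tU)^{-1}$ obeys $\dot W=-W\dot KW$. At the end of a finished flow, $G=G^0-G^0WG^0$ as formal series. Let $\kappa_f(p_1,p_1';\dots;p_f,p_f')$ be the joint cumulant of $f$ copies ("lines") of $W$, with the momentum delta function removed. Each line may have its own $z$ and its own coupling $\lambda\zeta_j$, where $|\zeta_j|=1$. By Wick's theorem the coefficient $\kappa_{f,k}$ of $\lambda^{2k}$ is a finite sum of smooth connected diagrams. It vanishes unless $k\ge\max(1,f-1)$, and odd orders vanish.

The formula for a cumulant containing a product gives
$$\dot\kappa_f=-\mathcal L_f-\mathcal T_f,\qquad \mathcal L_f=\sum_j\int_q\kappa_{f+1}\cdot\dot K(q),\qquad \mathcal T_f=\sum_j\sum_I\kappa_{|I|+1}\,\dot K\,\kappa_{f-|I|}.\tag{5}$$
Here line $j$ is split into two lines, which inherit its $z$ and $\zeta$ and are joined by $\dot K$. In the loop term both belong to one cumulant. In the tree term they belong to different cumulants, and $I$ is the set of other lines accompanying the first.

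Let $\partial$ stand for a derivative that shifts two of the momenta while preserving their conservation law. Put
$$\|\kappa\|_t=\sup|\kappa|+\Lambda\sup|\partial\kappa|,$$
with suprema over components, momenta and the allowed $z_j,\zeta_j$. For $\kappa_1$ the first supremum is restricted to $\omega\le6\Lambda$. This suffices because $\kappa_1$ enters the right side of (5) only next to $\dot K$.

The counterterms are fixed by symmetry. We have $\tau_2W(z)\tau_2=-W(-z)$. Reflection in the diagonal through a node acts as conjugation by $\tau_3$. All nodes are related by lattice symmetries and, for $r=2$, by $(-1)^{x_1+x_2}\tau_3$, which commutes with $H$. Hence, in the first stage, $\mathcal L_1(p_a,z=0)$ is a real multiple of $\tau_3$ and $\partial_z\mathcal L_1(p_a,0)$ is a scalar, both independent of $a$. We set
$$\nu_k\tau_3=\int_0^N\mathcal L_{1,k}(t;p_a,0)\,dt\qquad(\zeta=1).\tag{6}$$
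The right side involves only $\nu_1,\dots,\nu_{k-1}$.

The basic estimate is that, for a sufficiently large constant $M$ and all $k\le N$,
$$\|\kappa_{f,k}\|_t\le b_{f,k}\Lambda^{2-f},\qquad b_{f,k}=\frac{4\,f!\,M^{2k-f}N^{k-f+1}}{f^3k^2}.\tag{7}$$
We use induction upwards in $k$ and, at fixed $k$, downwards in $f$. The term $\kappa_{2,1}=\zeta_1\zeta_2\,\tau_3\otimes\tau_3$ does not flow and satisfies (7). For the other terms the induction hypothesis gives
$$\|\mathcal L_{f,k}\|_t\le\frac{Cf^2}{MN}\,b_{f,k}\Lambda^{2-f},\qquad \|\mathcal T_{f,k}\|_t\le\frac{Cf}{M}\,b_{f,k}\Lambda^{2-f}.\tag{8}$$
The first bound uses $\int_q|\dot K|\le C\Lambda$, and this term is present only when $f\le k\le N$. For the second, there are $f\binom{f-1}{f_1-1}$ trees with $f_1+f_2=f+1$, and this number times $f_1!f_2!$ equals $f!f_1f_2$. One then uses $\sum(f_1f_2)^{-2}\le Cf^{-2}$ and $\sum_{k_1+k_2=k}(k_1k_2)^{-2}\le Ck^{-2}$.

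If $f\ge3$, the initial value is zero. Integration of $\Lambda^{2-f}$ over time supplies a factor $1/(f-2)$, so (7) holds with an extra factor $C/M$.

If $f\le2$, the loop term is integrated over a time at most $N+1$, which the factor $1/N$ in (8) compensates. Every tree term has $\dot K$ at an external momentum, so at fixed momenta it acts for a time less than 2. This bounds $\kappa_2$, $\partial\kappa_2$ and $\partial\kappa_1$, again with the factor $C/M$.

It remains to bound $\kappa_1$ at a node. In the first stage no tree term acts there, so (6) gives
$$\kappa_{1,k}(t;p_a,z)=\int_t^N\mathcal L_{1,k}(t';p_a,0)\,dt'-\int_0^t\big[\mathcal L_{1,k}(t';p_a,z)-\mathcal L_{1,k}(t';p_a,0)\big]dt' .$$
The loop term is analytic in $|z|<\Lambda_{t'}/2$. By (8) and the Schwarz lemma, the right side is at most $Cb_{1,k}(\Lambda+N|z|)/MN\le Cb_{1,k}\Lambda/M$. The finishing stage adds at most the same amount. Together with the bound on $\partial\kappa_1$, this proves (7) for large $M$.

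Now choose $N$ to be the largest integer with $u=M^2gN\le e^{-12}/9$. By (6) and (8), $|\nu_k|g^k\le Cu^k/N$. The total counterterm is therefore $O(g)$, and it is continuous in $\hat\mu$. The intermediate value theorem gives $\hat\mu=\mu+O(g)$ with $\hat\mu-\sum\nu_kg^k=\mu$, so that $H_0+U$ is exactly (1).

We next pass from the formal series to the true resolvent. Let $z$ be allowed in a finished flow, let $\delta_y$ embed $\mathbb C^2$ at site $y$, and let $\psi_m$ be the term of order $\lambda^m$ in $G\delta_0$. Note that $\int_p|G^0|^2\le CN$.

Averaging over the $\zeta_j$ shows that (7) also bounds the part of $\kappa_{2,m}$ of order $m$ on each line. Applied to lines with $z$ and $\bar z$, it bounds the variance of $\psi_m$ by $CN^2g^mb_{2,m}$. For the mean we use $|\kappa_{1,k}(p)|\le Cb_{1,k}(\Lambda+\omega(p))$. Thus
$$\langle\|\psi_m\|^2\rangle\le CNu^m,\qquad m\le N .$$
For Gaussian polynomials of degree $m$ the $L^4$ norm is at most $3^{m/2}$ times the $L^2$ norm [14]. Minkowski's inequality extends this to $\ell^2$-valued polynomials.

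The vector $(H-z)\sum_{m\le N}\psi_m-\delta_0$ consists of $\lambda v\tau_3\psi_N$ and the terms $\nu_kg^k\tau_3\psi_m$ with $m+2k>N$. Its $L^4$ norm is therefore at most $CN^{3/2}(9u)^{N/2}$. Since $\|G\|\le Ce^N$, we obtain
$$\Big\langle\Big\|G\delta_0-\sum_{m\le N}\psi_m\Big\|^4\Big\rangle^{1/4}\le Ce^{-4N},\qquad \langle\|G\delta_0\|^4\rangle\le CN^2 .\tag{9}$$

To extract the DOS, take $z=i\eta$ with $\eta=\Lambda_s/4$, and consider
$$J(\eta)=\int\frac{2\eta^2\,dn(E)}{(E^2+\eta^2)^2}=-z\frac d{dz}\frac{\mathcal G(z)}z .$$
The second equality holds because $n$ is even. Let $J_0$ be the same quantity for $H_0$. As formal series,
$$J-J_0=\mathcal DF,\qquad \mathcal D=\partial_z^2-z^{-1}\partial_z,\qquad F=\langle{\rm tr}[\ln(1+G^0U)]_{00}\rangle=\int_0^{s+1}\!dt\int_p{\rm tr}\,\dot K\kappa_1 .\tag{10}$$
By (7), the order $g^k$ of the integrand at time $t$ is at most $Cu^k\Lambda_t^2$. For $t\le s$ it is even and analytic in $|z|<\Lambda_t/2$. Since $\mathcal D$ annihilates 1 and $z^2$, it turns this bound into $Cu^k\eta^2/\Lambda_t^2$. For $t\ge s$, Cauchy's estimate around $i\eta$ gives $Cu^k$. With (9) and another Cauchy estimate,
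$$J=J_0+\sum_{1\le k\le N/2}J_k+O(e^{-3N}),\qquad |J_k|\le Cu^k,\tag{11}$$
where $J_k$ is the term of order $g^k$. Since $J_0\le C$ and $\mathcal N(\eta)\le2\eta^2J(\eta)$, we have $\mathcal N(E)\le CE^2$ for all $E\ge\Lambda_N/4$.

The geometric bound in (11) lets us take the limit in (iii) order by order. In this part of the argument, $O(\cdot)$ refers to each fixed order of the series, with a constant depending on the order, and all lines have the same $z$ and $\zeta=1$. Since $gN$ is bounded, (7) reads $\|\kappa_f\|_t=O(g^{f-1}\Lambda^{2-f})$.

At $z=0$ there is an improvement:
$$\partial\kappa_2=O(g^2/\Lambda),\qquad \partial\mathcal L_1=O(g^2),\qquad \|\kappa_1\|_t=O(g\Lambda).\tag{12}$$
Indeed, the last bound at lower orders gives $\partial\dot\kappa_2=O(g^2/\Lambda)$, and hence the first two bounds. Integrating $\partial\mathcal L_1$ and the tree term gives $\partial\kappa_1=O(g)$, and (6) gives $\kappa_1(p_a)=O(g\Lambda)$.

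Define $Z_t=1+\int_0^t\partial_z\mathcal L_1(t';p_a,0)\,dt'$, held constant in the finishing stage, and put $\Sigma=(1-Z_t)z$. Then $\dot Z=O(g)$. Suppose $\dot K_t(p)\neq0$. No tree term has acted on $\kappa_1(p)$ before the time $\max(0,t-2)$, and for earlier $t'$, (12) and analyticity give
$$\mathcal L_1(t';p,z)=\mathcal L_1(t';p_a,0)+z\,\partial_z\mathcal L_1(t';p_a,0)+O(g^2\Lambda_t+g\Lambda_t^2/\Lambda_{t'}).$$
Here $p_a$ is the nearest node. During the remaining time $\dot\kappa_1=-\kappa_1\dot K\kappa_1+O(g\Lambda)$. Therefore
$$\kappa_1(p,z)=\Sigma\,(1+K_t\Sigma)^{-1}+O(g\Lambda).\tag{13}$$

Insert (13) in (10) and replace $Z_t$ by $Z_s$. After applying $\mathcal D$, the error at time $t$ is $O(g(1+|s-t|)\eta^2/\Lambda_t^2)$, whose integral is $O(g)$. The main term integrates to $\int_p{\rm tr}\ln(1+G^0\Sigma)$. This gives
$$J(\eta)=Z_s^2\,J_0(Z_s\eta)+O(g).\tag{14}$$
Here $J_0(Z\eta)=\int_p4Z^2\eta^2(\omega^2+Z^2\eta^2)^{-2}$ tends to $2c_0$ as $\eta\to0$, uniformly for complex $Z$ near 1.

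To identify $Z_s$, let $g\Gamma_t$ be $\kappa_2$ at the nodes and at $z=0$. The argument for (13) also applies to $\kappa_2(p_a,q;q,p_a)$ on the support of $\dot K(q)$. Up to $O(g^2)$ it equals $g\Gamma_t$, with each leg carrying $q$ multiplied by $(1+K\Sigma)^{-1}$. At $z=0$,
$$\partial_z\big[(1+K\Sigma)^{-2}\dot K\big]=\omega^{-2}\,\partial_t\big[\chi+(Z-1)\chi^2\big].$$
The integral of this around one node is $Z/2\pi v_Fv_\Delta+O(\Lambda)$. With $d\theta=g\,dt/2\pi v_Fv_\Delta$, we obtain the second equation of (4), with an error $O(g^2+g\Lambda)$ in $\dot Z$.

For $\Gamma$ we have $g\dot\Gamma=-\mathcal L_2$, so we need $\kappa_3$ at $z=0$ with momenta within $O(\Lambda)$ of nodes. By (12), all terms of $\dot\kappa_3$ except the trees $\kappa_2\dot K\kappa_2$ are $O(g^3/\Lambda)$. The internal momentum of such a tree is within $O(\Lambda)$ of some $p_a+p_b-p_c$. Because $\mu\ne0$, this point is either a node for all $\hat\mu$ near $\mu$, or stays a fixed distance from the nodes.

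In the second case the tree contributes $O(g^2)$. In the first it acts only at times $t-O(1)$, when each $\kappa_2$ equals $g\Gamma_t+O(g^2)$. Thus $\kappa_3$ is the sum of the trees $-g^2\Gamma_tK_t\Gamma_t$, up to $O(g^3/\Lambda+g^2)$.

Now close the loop with $\dot K$. Diagrams with a propagator on an external leg vanish, since $K(p_a)=0$. What remains are the two vertex corrections, the crossed ladder and the direct ladder, each containing $\partial_t(K\otimes K)$. Linearize $H_0$ at the nodes. The radial integral of $\partial_t(\chi\chi)$ against $d|q|/|q|$ is 1, and the direct ladder acquires a minus sign from its opposite momenta. This is the first equation of (4), with an error $O(g^2+g\Lambda)$ in $\dot\Gamma$.

Both errors integrate to $O(g)$ over $t\le N$. Hence each order of $Z_s$ converges to the corresponding Taylor term of $Z(\theta)$. Choose $\theta_0$ small enough that this Taylor series converges and that the energies in (iii) satisfy $E\gg\Lambda_N$. Then (11) and (14) give $J(E\sqrt y)\to2c_0Z(\theta)^2$ for every $y>0$.

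Let $m_g$ be the image of $E^{-2}dn(E')$ under $x=(E'/E)^2$. We have shown that $\int(x+y)^{-2}dm_g\to c_0Z^2/y$. The continuity theorem for Stieltjes transforms gives $m_g\to c_0Z^2dx$ vaguely, and so $\mathcal N(E)/E^2=m_g([0,1])\to c_0Z^2$.

The coefficients in (3) follow by counting nodes. At $\theta=0$ we have $(\ln Z)'=4r$. The four terms of (4), in the order written, contribute $6(r-1)$, $6(r-1)$, $16r^2$ and $3r$ to $(\ln Z)''$. To check this, use $S_{-p}=-S_p$ and, for $r=2$, $S_{p+(\pi,\pi)}=\tau_3S_p\tau_3$. Pairs of nodes on different diagonals drop out of the averaged traces. In the last term, opposite nodes occur in $4r$ ways and equal nodes in $r$ ways, with opposite signs. Each of the first two terms vanishes for $r=1$ and gives $8-2$ for $r=2$. This proves (iii).

The Fermi level itself requires a different argument. The idea is that a resonance spread over a large region is very sensitive to the potential, so it is unlikely to lie at zero energy. Fix $\eta=\Lambda_N/4$ and $0<\epsilon\le\eta$, and write $G=G(i\epsilon)$ and $R=G(i\eta)$.

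We write $Y\prec\eta^\beta$ if, for every $\alpha>0$, there is $c>0$ with $\mathbb P(|Y|>\eta^{\beta-\alpha})\le\eta^c$ for small $g$, uniformly in $\epsilon$. Powers of $N$ and of $1/g$ are $\prec1$. Our aim is to show
$$G_{00}-R_{00}\prec\eta^{1/8}.\tag{15}$$

The blocks of $\epsilon+iH$ are real quaternions, and so are those of its inverse. Each $G_{xy}$ is therefore a multiple of a unitary matrix, and the operator norms $|G_{xy}|=|G_{yx}|$ multiply exactly. Since $G$ is symmetric, the Schur formula gives
$$G_{xx}^{-1}=(V_x-a_3)\tau_3+a_1\tau_1-ia_0,\qquad a_0>0,\tag{16}$$
with real $a_j$ independent of $V_x$. Hence $\langle|G_{xx}|^{1/2}\rangle\le Cg^{-1/4}$.

Let a prime denote independent resampling of $V_y$. The resolvent identity gives $|V_y-V_y'|\,|G_{xy}|\,|G'_{xy}|\le|G_{xx}|+|G'_{xx}|$. Taking fourth roots and using the Cauchy–Schwarz inequality, we get the fractional moment bound (compare Ref. [15])
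$$\langle|G_{xy}|^{1/4}\rangle\le Cg^{-1/8}.\tag{17}$$

Let $\Omega=\{|x|\le N^2/\eta\}$. We claim that $1_\Omega G1_\Omega=X+Y$, where
$$\|X\|\prec\eta^{-1},\quad \sum_{y\in\Omega}\|X\delta_y\|^2\|X^*\delta_y\|^2\prec\eta^{-2},\quad {\rm rank}\,Y\prec1,\quad \|Y\|\prec\eta^{-16}.\tag{18}$$
Put $T=i(\epsilon-\eta)R$ and $l=N^3$. Then $\|T\|\le1$ and $G=\sum_{j<l}T^jR+T^lG$. The sum is a function of $H$ bounded by $l|R|$, so by (9) its restriction to $\Omega$ obeys the bounds stated for $X$.

For the last term we use Combes–Thomas weights [15]. Let $w=e^{c\eta|x|/l}$, with $c\le1/2$ so small that $\|w^{-j}Hw^j-H\|\le\eta/2$ for $j\le l$. Then
$$1_\Omega T^lG1_\Omega=(1_\Omega w^{l+1})\,T_l\cdots T_1\,(w^{-1}G1_\Omega),\qquad T_j=w^{-j-1}Tw^j .$$
All the $T_j$ have Hilbert–Schmidt norm at most $2\eta\|w^{-1}R\|_{HS}$, which is $\prec1$ by (9). Removing the singular values above $1/2$ from each factor writes their product as an operator of rank $\prec1$ plus one of norm at most $2^{-l}$.

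The first bracket has norm at most $e^{N^2}$. By (17), both the last bracket and $1_\Omega G1_\Omega$ have norm $\prec\eta^{-16}$. The part of norm $2^{-l}$ thus contributes less than any fixed power of $\eta$ and can be included in $X$. This proves (18).

We now use a Gaussian rotation, adapting an argument that Kane applied to polynomials [16]. Take an independent copy $V'$ of the potential, and replace $V$ on $\Omega$ by $V\cos\phi+V'\sin\phi$. This adds to $H$ the term
$$U_\phi=\tau_3\big[V'\sin\phi+V(\cos\phi-1)\big]1_\Omega .$$
Averaging over $V'$ and using (18) gives $\|X\tau_3V'X\|_{HS}\prec\eta^{-1}$. Also $\max_\Omega(|V|+|V'|)\prec1$. With $\phi_0=\eta^{3/4}$ we find, uniformly for complex $|\phi|\le4\phi_0$,
$$\|(XU_\phi)^2\|\prec(\phi_0\eta^{-1}+\phi_0^2\eta^{-2})\phi_0\le2\eta^{1/4}.$$
So, outside an event of probability $\eta^c$, $(1+XU_\phi)^{-1}$ is analytic in this disc and bounded by a power of $1/\eta$. On $\Omega$ the perturbed resolvent is
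$$(1+Y_\phi)^{-1}(1+XU_\phi)^{-1}(X+Y),\qquad Y_\phi=(1+XU_\phi)^{-1}YU_\phi .$$

Let $h(\phi)$ be a matrix entry of its $00$ block, and define
$$P=\det(1+Y_\phi),\qquad Q=P\,[1+h(\phi)-h(0)].$$
Both functions are analytic and equal 1 at $\phi=0$. The determinant and the adjugate of $1+Y_\phi$ are bounded by $(1+\|Y_\phi\|)^{{\rm rank}\,Y}$. Hence $|P|,|Q|\le e^\Theta$ in the disc, with $2\le\Theta\prec1$.

By Jensen's formula, such a function has at most $C\Theta$ zeros $\phi_j$ in $|\phi|\le2\phi_0$. By Landau's lemma [17], its logarithmic derivative in $|\phi|\le\phi_0$ is $\sum_j(\phi-\phi_j)^{-1}+O(\Theta/\phi_0)$. The averages of $|P'/P|^{1/2}$ and $|Q'/Q|^{1/2}$ over $[0,\phi_0]$ are therefore at most $C\Theta\phi_0^{-1/2}$.

Choose $\phi$ independently and uniformly in this interval. By (17), $h(\phi)$ and $h(0)$ are $\prec1$, so
$$h'(\phi)=[1+h(\phi)-h(0)]\,(Q'/Q-P'/P)\prec\eta^{-3/4}.$$
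By rotation invariance of the Gaussian pair $(V,V')$, $h'(\phi)$ has the same law as $h'(0)$. The latter is an entry of $-\sum_{y\in\Omega}V_y'G_{0y}\tau_3G_{y0}$.

Given $V$, this matrix is Gaussian with total variance $2g\sum_\Omega|G_{0y}|^4$, by the quaternion property. One of its eight real components carries at least an eighth of that variance, and exceeds its standard deviation in modulus with probability greater than $0.3$. Consequently
$$\sum_{y\in\Omega}|G_{0y}|^4\prec\eta^{-3/2}.\tag{19}$$

Now $G_{00}-R_{00}=i(\epsilon-\eta)\sum_yR_{0y}G_{y0}$. The sites outside $\Omega$ are negligible, by (17) and the Combes–Thomas bound $|R_{0y}|\le2\eta^{-1}e^{-c\eta|y|}$. By Hölder's inequality, (9) and (19), the sites in $\Omega$ contribute at most
$$C\eta\,\|R\delta_0\|\,|\Omega|^{1/4}\Big(\sum_\Omega|G_{0y}|^4\Big)^{1/4}\prec\eta^{1-1/2-3/8}.$$
This proves (15).

It remains to turn this estimate in probability into one for the average. By (16), ${\rm Im}\,G_{00}$ is the scalar $I=a_0|G_{00}|^2$, and $\rho_\epsilon=2\langle I\rangle/\pi$. Since ${\rm Im}\,R_{00}\prec\eta$, (15) and (9) show that, for $\delta=\eta^c$ with $c$ small,
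$$\mathbb P(I>\delta)\le\delta^2,\qquad \mathbb P(|G_{00}|>1/2\delta)\le2\delta^2 .$$
The event $|G_{00}|\le1/\delta$ thus contributes at most $2\delta$ to $\langle I\rangle$.

On its complement, $a_0^2+a_1^2<\delta^2$ and $|V_0-a_3|<\delta$. Integrate over $V_0$ first, using $\int I\,dV_0\le\pi$. On the interval $|V_0-a_3|<\delta$ the Gaussian density exceeds its mean value by at most $C\delta/g$, and $|G_{00}|>1/2\delta$ throughout. The complement therefore contributes at most
$$\frac{\pi}{2\delta}\,\mathbb P(|G_{00}|>1/2\delta)+\frac{C\delta}g\le\frac{C\delta}g .$$
Since $\ln(1/\eta)$ is of order $1/g$, this gives $\rho_\epsilon\le e^{-c/g}$. For $E\le\eta$ we have $\mathcal N(E)\le2\pi E\rho_E$, and larger $E$ were covered after (11). This proves (i).

The lower bound (ii) is a quantitative form of the positivity established in Refs. [4,8]. For $r=2$ the conservation law forces $a_1=0$ in (16). With probability at least $1/2$, $|V_x|\le1$ at the origin and at the sites coupled to it. On this event the equation $(H-i\epsilon)G=1$ gives one of these sites $y$ with $|G_{0y}|\ge c_1$, for some constant $c_1\in(0,1]$.

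Put $c_2=c_1^2/4$. If both $|G_{00}|$ and $|G_{yy}|$ are less than $c_2$, raise $V_y$ by 1. Then $G_{00}$ becomes $G_{00}-G_{0y}(\tau_3+G_{yy})^{-1}G_{y0}$, whose norm is at least $c_2$. The shift lowers the probability density by at most a factor $e^{3/2g}$.

By translation invariance, the event $\{|V_0|\le1,\ |G_{00}|\ge c_2\}$ therefore has probability at least $ce^{-3/2g}$. On it $|a_3|,a_0\le C$, a condition that does not involve $V_0$. Under this condition the Gaussian average of $I=a_0/[(V_0-a_3)^2+a_0^2]$ over $V_0$ is at least $e^{-C/g}$. This proves (ii).

For the model of Ref. [1], the comparison requested in Ref. [2] can now be made. At equal widths $\gamma=\sqrt g$, Lorentzian disorder gives a Fermi-level DOS of order $\gamma\ln(1/\gamma)$, while the Gaussian value lies between $e^{-C/\gamma^2}$ and $e^{-c/\gamma^2}$. At higher energies the Gaussian DOS contains the logarithms of Ref. [3], crossed diagrams included. The noncrossing approximation would give $Z^2=(1-4r\theta)^{-2}$, with 48 and 192 in place of 51 and 210 in (3). For the standard model, (2) excludes any residual DOS of the order of a power of the disorder. We have not proved that it vanishes exactly, as predicted in Refs. [5,6], nor have we determined the best constants $c$, $C$ and $\theta_0$.

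---

[1] K. Ziegler, M. H. Hettler and P. J. Hirschfeld, Phys. Rev. Lett. **77**, 3013 (1996).

[2] A. A. Nersesyan and A. M. Tsvelik, arXiv:cond-mat/9701191.

[3] A. A. Nersesyan, A. M. Tsvelik and F. Wenger, Phys. Rev. Lett. **72**, 2628 (1994); Nucl. Phys. B **438**, 561 (1995).

[4] K. Ziegler, M. H. Hettler and P. J. Hirschfeld, arXiv:cond-mat/9703048; Phys. Rev. B **57**, 10825 (1998).

[5] A. Altland, B. D. Simons and M. R. Zirnbauer, Phys. Rep. **359**, 283 (2002).

[6] T. Senthil, M. P. A. Fisher, L. Balents and C. Nayak, Phys. Rev. Lett. **81**, 4704 (1998); T. Senthil and M. P. A. Fisher, Phys. Rev. B **60**, 6893 (1999).

[7] L. P. Gor'kov and P. A. Kalugin, JETP Lett. **41**, 253 (1985); P. A. Lee, Phys. Rev. Lett. **71**, 1887 (1993).

[8] F. Wegner, Z. Phys. B **44**, 9 (1981). For related superconducting operators see W. Kirsch, B. Metzger and P. Müller, J. Stat. Phys. **143**, 1035 (2011).

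[9] G. Antinucci, L. Fresta and M. Porta, arXiv:1901.04617.

[10] S. Gabriel and T. Rosati, arXiv:2602.22509.

[11] Y. Deng and H. Shen, arXiv:2607.10105.

[12] J. Polchinski, Nucl. Phys. B **231**, 269 (1984); P. Duch, *Flow equation approach to singular stochastic PDEs*, arXiv:2109.11380.

[13] C. de Calan and V. Rivasseau, Commun. Math. Phys. **82**, 69 (1981). For a proof by flow equations see G. Keller, ibid. **161**, 311 (1994).

[14] S. Janson, *Gaussian Hilbert Spaces* (Cambridge, 1997), Chap. 5.

[15] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993); J. M. Combes and L. Thomas, ibid. **34**, 251 (1973).

[16] D. M. Kane, Comput. Complexity **23**, 151 (2014).

[17] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed. (Oxford, 1986), §3.9, Lemma α.
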